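\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, enumitem}
\usepackage[colorlinks=false]{hyperref}

\title{The largest area covered by zones of given total width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\maketitle

\begin{abstract}
  We show that zones, and more generally spherical segments, of total width
  $\omega<\pi$ cover no more of the unit sphere than a single zone of width
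  $\omega$. This strengthens Fejes T\'oth's zone conjecture, proved by Jiang and
  Polyanskii, to a sharp bound for every $\omega$ in every dimension. The same
  method shows that planks covering the unit sphere of $\R^m$, $m\ge3$, have
  total width at least $2$, as conjectured by Glazyrin, Karasev and Polyanskii.
\end{abstract}

\section{Introduction}\label{intro}

The closed region bounded by two parallel hyperplanes is called a \emph{plank},
and the distance between the hyperplanes is its \emph{width}. Bang~\cite{Bang},
solving a problem that goes back to Tarski and Moese~\cite{Moese}, proved that
several planks cannot cover a convex body with less total width than a single
plank needs. In 1973, Fejes T\'oth~\cite{FT} proposed a spherical version.

Let $S^d\subset\R^{d+1}$ be the unit sphere, and let $\sigma$ be its uniform
probability measure. A \emph{spherical segment} with \emph{axis} $u\in S^d$ is a
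set
\begin{equation}\label{segment}
  P=\{x\in S^d: p\le \ip{x}{u}\le q\},\qquad -1\le p<q\le 1.
\end{equation}
Its \emph{width} is the angle $\arcsin q-\arcsin p$, and it is a \emph{zone} if
$p=-q$. Fejes T\'oth's conjecture was proved by Jiang and Polyanskii~\cite{JP}.

\begin{quote}
  \textbf{The zone theorem.} Zones of total width less than $\pi$ do not cover
  $S^d$.
\end{quote}

Ortega-Moreno~\cite{OM} and Zhao~\cite{Zhao} found polynomial proofs for equal
zones, and Polyanskii~\cite{Pol} strengthened the theorem to a statement about
non-separable families of caps. Glazyrin, Karasev and Polyanskii~\cite{GKP1}
extended it to arbitrary spherical segments, which settled Conjectures 1 and 2
of \cite{JP}.

These results produce an uncovered point. We ask how much of the sphere must
remain uncovered. For planks and the Euclidean ball, this question is due to
K.~Bezdek \cite[Problem 5.1]{KBez}, and Bakaev and Polyanskii~\cite{BP} recently
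showed that one central plank is optimal. Our main result answers the question
on the sphere.

\begin{theorem}\label{main1}
  Let $P_1,\dots,P_n$ be spherical segments on $S^d$ of total width
  $\omega<\pi$, and let $Z$ be a zone of width $\omega$. Then
  \[
    \sigma(P_1\cup\dots\cup P_n)\le\sigma(Z).
  \]
  For $d\ge2$, equality holds if and only if the segments have the same axis up
  to sign, their interiors are disjoint, and their union is a zone.
\end{theorem}

\begin{remark}
  As $\sigma(Z)<1$, Theorem~\ref{main1} contains the zone theorem and its
  extension to segments. Adding up areas cannot prove it, because two zones of
  width $\omega/2$ have larger total area than $Z$ when $d\ge2$.
\end{remark}

One may also measure the segment \eqref{segment} by the Euclidean width $q-p$ of
its plank. On $S^2$ this is proportional to the area, which is how Moese treated
the plank problem for the disk. In higher dimensions there is the following
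strengthening of Bang's theorem for the ball, posed in
\cite[Conjecture 1.17]{GKP1}. It is restated in \cite{GKP2} as a problem that
resists both Bang's method and the polynomial method.

\begin{quote}
  \textbf{The conjecture of Glazyrin, Karasev and Polyanskii.} For $d\ge3$,
  finitely many planks of total width less than $2$ do not cover $S^d$.
\end{quote}

We prove this conjecture, and in even dimensions we also find the largest
measure that can be covered.

\begin{theorem}\label{main2}
  Let $d\ge2$. Finitely many planks in $\R^{d+1}$ of total width $w<2$ do not
  cover $S^d$. If $d$ is even, then the part of $S^d$ that they cover has measure
  at most $\sigma(\{x:|x_1|\le w/2\})$.
\end{theorem}

The two theorems belong to one family. For a real number $k\ge1$, define the
\emph{$k$-width} of the segment \eqref{segment} by
\[
  w_k(P):=\int_p^q\rho(z)\,dz,\qquad\text{where }\rho(z):=(1-z^2)^{k/2-1}.
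\]
Then $w_1$ is the angular width, $w_2$ is the Euclidean width, and $w_d$ is
proportional to $\sigma$.

\begin{theorem}\label{main3}
  Let $1\le k\le d$, and let $P_1,\dots,P_n$ be spherical segments on $S^d$ with
  $\sum_i w_k(P_i)<w_k(S^d)$.
  \begin{enumerate}[label=(\alph*), noitemsep]
    \item The segments do not cover $S^d$.
    \item If $d/k$ is an integer and $Z$ is a zone with
    $w_k(Z)=\sum_i w_k(P_i)$, then $\sigma(P_1\cup\dots\cup P_n)\le\sigma(Z)$.
  \end{enumerate}
\end{theorem}

Both parts are sharp, as one sees by slicing the sphere or a zone into parallel
segments. The three theorems are proved in Section~\ref{proofs}.
Section~\ref{corollaries} gives quantitative forms of several corollaries from
\cite{JP}, and Section~\ref{open} lists what remains open.

\section{Proofs of Theorems~\ref{main1}, \ref{main2} and \ref{main3}}\label{proofs}

Like Bang's proof and the polynomial proofs \cite{OM,Zhao,GKP1}, ours locates
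uncovered points by maximizing a function. It has two steps.
\begin{enumerate}[noitemsep]
  \item We attach to each segment a potential that is strongly convex across the
  segment and only slightly concave elsewhere. The sum of the potentials cannot
  attain its maximum on a segment.
  \item We measure the set of points that behave like maxima, by an estimate of
  Alexandrov--Bakelman--Pucci type followed by a Brunn--Minkowski inequality.
\end{enumerate}
Part (a) of Theorem~\ref{main3} needs only the first step, that is,
Lemma~\ref{potential}.

We regard the Riemannian Hessian of a function on $S^d$ as a symmetric operator
on the tangent space, and we write $I$ for the identity operator. Put
\[
  A[h]:=\Hess h+hI.
\]
Given an axis $u$, let $z:=\ip{x}{u}$, and let $E$ be the orthogonal projection
of the tangent space at $x$ onto the direction of $u-zx$. At $x=\pm u$, let $E$
be any orthogonal projection of rank one. If $f(x)=\phi(z)$, then
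$\Hess f=(1-z^2)\phi''E-z\phi'I$. In terms of the operator
\[
  \cL\phi:=(1-z^2)\phi''-kz\phi'=\rho^{-1}\bigl((1-z^2)^{k/2}\phi'\bigr)',
\]
this says that for every real $c$,
\begin{equation}\label{zonal}
  \Hess f+cI=(\cL\phi+kc)\,E+(c-z\phi')(I-kE).
\end{equation}

\begin{lemma}\label{potential}
  Let $\eta$ be an even continuous function on $[-1,1]$ such that
  \begin{equation}\label{profile}
    kz\int_z^1\eta\rho\le(1-z^2)^{k/2}\eta(z)\quad\text{for }0\le z<1.
  \end{equation}
  Let $\chi\ge0$ be bounded and piecewise continuous on $[-1,1]$, and suppose
  that $\int_{-1}^1\chi\rho=\lambda\int_{-1}^1\eta\rho$ with $\lambda>0$. Then
  for every axis $u$ there are functions $f\in C^{1,1}(S^d)$ and $\tau\ge0$ such
  that, almost everywhere,
  \begin{equation}\label{M}
    \Hess f+\lambda\eta(z)I=k\chi(z)E+\tau(I-kE).
  \end{equation}
  If $\chi$ is continuous, then $f\in C^2(S^d)$ and \eqref{M} holds everywhere.
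\end{lemma}

\begin{proof}
  Take $f(x)=\phi(z)$, where
  \[
    \phi'(z)=\frac{k}{(1-z^2)^{k/2}}\int_z^1(\lambda\eta-\chi)\rho
    =\frac{-k}{(1-z^2)^{k/2}}\int_{-1}^z(\lambda\eta-\chi)\rho .
  \]
  Then $\cL\phi+k\lambda\eta=k\chi$, so \eqref{zonal} gives \eqref{M} with
  $\tau=\lambda\eta-z\phi'$. For $z\ge0$, the first formula for $\phi'$, together
  with $\chi\ge0$ and \eqref{profile}, shows that $\tau\ge0$. For $z\le0$, use
  the second formula and the evenness of $\eta$.

  Since $k(1-z^2)^{-k/2}\int_z^1\rho\to1$ as $z\to1$, the function $\phi'$ is
  bounded. Hence $f$ is $C^1$ with bounded Hessian. If $\chi$ is continuous, the
  same limit gives $\tau\to\chi(\pm1)$ as $z\to\pm1$. The right side of
  \eqref{M} then tends to $\chi(\pm1)I$ at the poles, and equals $\chi(\pm1)I$
  there for any choice of $E$. So $f$ is $C^2$ and \eqref{M} holds everywhere.
\end{proof}

\begin{remark}\label{constant}
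  The constant $\eta=1$ satisfies \eqref{profile}, because
  $kz\int_z^1\rho\le\int_z^1kt\rho(t)\,dt=(1-z^2)^{k/2}$. With this choice and
  above the support of $\chi$, the potential is, up to an additive constant,
  $-\frac\lambda2\arccos^2z$ for $k=1$ and $2\lambda\log(1+z)$ for $k=2$.
\end{remark}

For the sharp bound on the measure, $\eta$ has to be adapted to the extremal
zone.

\begin{lemma}\label{model}
  For $0<a<1$ there is an even function $H\in C^{1,1}[-1,1]$ with the following
  properties.
  \begin{enumerate}[label=(\roman*), noitemsep]
    \item For $h(x)=H(z)$, the operator $A[h]$ equals $I$ where $|z|>a$, and is
    a positive multiple of $I-kE$ where $|z|<a$.
    \item The function $\eta:=1-H$ satisfies \eqref{profile}, and
    $\int_{-1}^1\eta\rho=\int_{-a}^a\rho$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\beta(z):=\bigl(\frac{1-a^2}{1-z^2}\bigr)^{k/2}$ for $|z|\le a$, and
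  $\beta(z):=1$ otherwise. Define $H$ by
  \[
    H(0)=\beta(0),\qquad H'(0)=0,\qquad
    H''=-\frac{k\beta}{1-z^2}\,\one_{\{|z|<a\}}.
  \]
  Since $-zH''=\beta'$, we have $H-zH'=\beta$. Therefore
  $\cL H+kH=(1-z^2)H''+k\beta=k\one_{\{|z|>a\}}$, and (i) follows from
  \eqref{zonal} with $c=H(z)$.

  For $\eta=1-H$ we get $\eta-z\eta'=1-\beta$ and
  $\cL\eta+k\eta=k\one_{\{|z|<a\}}$. Multiplying the latter by $\rho$ and
  integrating, we obtain
  \[
    k\int_z^1\eta\rho=(1-z^2)^{k/2}\eta'(z)+k\int_z^1\one_{[-a,a]}\,\rho .
  \]
  The case $z=-1$ is the identity in (ii). For $0\le z<1$,
  \[
    kz\int_z^1\one_{[-a,a]}\,\rho\le\int_z^{\max\{z,a\}}kt\rho(t)\,dt
    =(1-z^2)^{k/2}(1-\beta(z)).
  \]
  Hence $kz\int_z^1\eta\rho\le(1-z^2)^{k/2}(z\eta'+1-\beta)=(1-z^2)^{k/2}\eta$.
\end{proof}

\begin{remark}\label{lens}
  For $k=1$, we have $H=\sqrt{(1-a^2)(1-z^2)}$ for $|z|\le a$ and $H=1-a|z|$
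  otherwise. Thus $h$ is the support function of the lens formed by intersecting
  the unit balls centered at $\pm au$. For $k>1$, the operator $I-kE$ has a
  negative eigenvalue, so we need a weaker notion of convexity.
\end{remark}

Fix an integer $1\le j\le d$. For a symmetric $d\times d$ matrix $B$, let
$e_r(B)$ be the $r$th elementary symmetric function of its eigenvalues,
normalized by $e_r(I)=1$. Let $\dot e_r(B)$ be the gradient of $e_r$ with respect
to $\ip{X}{Y}=\tr XY$. Note that
\begin{equation}\label{shift}
  \frac{d}{ds}\,e_r(B+sI)=r\,e_{r-1}(B+sI),\qquad
  \frac{d}{ds}\,\dot e_r(B+sI)=r\,\dot e_{r-1}(B+sI).
\end{equation}
The \emph{G{\aa}rding cone} $\Gamma$ is the closure of
$\{B:e_1(B),\dots,e_j(B)>0\}$. We use three classical facts; see \cite{Gar,CNS}
for the first two and \cite{Rei} for the third.
\begin{enumerate}[label=(G\arabic*)]
  \item $\Gamma$ is a convex cone containing the positive semidefinite matrices.
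  The function $e_j$ vanishes on $\partial\Gamma$, and $e_j^{1/j}$ is concave on
  $\Gamma$. In particular, $e_j(B+M)\ge e_j(B)$ for $B,M\in\Gamma$.
  \item For $1\le r\le j$, the matrix $\dot e_r(B)$ is positive definite in the
  interior of $\Gamma$.
  \item For smooth $h$ on $S^d$, the tensor field $\dot e_r(A[h])$ is
  divergence-free. (This holds for every Codazzi tensor, and $A[h]$ is one.)
\end{enumerate}
Theorem~\ref{main1} uses only $j=d$, where $e_j$ is the determinant and $\Gamma$
is the cone of positive semidefinite matrices.

Call $h\in C^{1,1}(S^d)$ \emph{admissible} if $A[h]\in\Gamma$ almost everywhere,
and set
\[
  V(h):=\int e_j(A[h])\,d\sigma .
\]
To \emph{mollify} a $C^{1,1}$ function, we average its rotated copies against a
smooth probability density on $SO(d+1)$ concentrated near the identity. The
results are smooth, and their Hessians stay bounded and converge in $L^1$. Since
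$\Gamma$ is convex and invariant under orthogonal conjugation, mollification
preserves admissibility.

\begin{lemma}\label{abp}
  Let $h$ be admissible and let $g\in C^{1,1}(S^d)$. Then
  \[
    \int_{\{\Hess g+hI\in\Gamma\}}e_j(\Hess g+hI)\,d\sigma\ge V(h).
  \]
\end{lemma}

\begin{proof}
  Write $B[v]:=\Hess v+hI$. If $h$ is replaced by $h+\eps$, both sides converge
  to their original values as $\eps\downarrow0$, because $\Gamma$ is closed. So
  we may assume that $A[h]-\eps I\in\Gamma$ almost everywhere for some $\eps>0$.

  Let $\cF$ be the family of semiconvex functions $v\le g$ such that
  $B[v]\in\Gamma$ almost everywhere, the Hessian being taken in Alexandrov's
  sense. This family is closed under taking the maximum of two functions, and it
  contains $h-\max(h-g)$. Hence $\hat g:=\sup\cF$ is bounded.

  \emph{Step 1: $\hat g\in C^{1,1}$ and $B[\hat g]\in\Gamma$ almost everywhere.}
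  We use the averaging argument familiar from the work of Bedford and
  Taylor~\cite{BT}. The constants below depend only on $g$, $h$ and $\eps$. Let
  $R_t$ be the rotation through a small angle $t$ in some $2$-plane. As $g$ and
  $h$ are $C^{1,1}$,
  \[
    \tfrac12(g\circ R_t+g\circ R_{-t})\le g+Ct^2,\qquad
    \tfrac12(h\circ R_t+h\circ R_{-t})\le h+Ct^2 .
  \]
  So for $v_1,v_2\in\cF$, the function $v:=\frac12(v_1\circ R_t+v_2\circ R_{-t})$
  satisfies $v\le g+Ct^2$ and $B[v]+Ct^2I\in\Gamma$. With $\delta:=Ct^2/\eps<1$,
  \[
    B[(1-\delta)v+\delta h]
    =(1-\delta)(B[v]+Ct^2I)+\delta(A[h]-\eps I)+\delta Ct^2I\in\Gamma .
  \]
  Thus $(1-\delta)v+\delta h-C't^2\in\cF$ for a suitable $C'$. Taking suprema over
  $v_1$ and $v_2$, and using that $\hat g$ is bounded, we get
  \[
    \hat g\circ R_t+\hat g\circ R_{-t}-2\hat g\le C''t^2 .
  \]
  Every great circle is an orbit of such rotations. Hence $\hat g$ is semiconcave,
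  and in particular continuous. By compactness, it is a uniform limit of members
  of $\cF$.

  The singular part of the distributional Hessian of a semiconvex function is
  positive semidefinite. So for $v\in\cF$, the distribution $B[v]$ is nonnegative
  on smooth tensor fields with values in the dual cone of $\Gamma$. This property
  passes to the limit $\hat g$. Testing with nonnegative multiples of $I$ shows
  that $\Delta\hat g$ is bounded below. Since $\Hess\hat g$ is bounded above, it
  is bounded. The claim follows.

  \emph{Step 2: the left side of the lemma is at least
  $\int e_j(B[\hat g])\,d\sigma$.} Almost everywhere on $\{\hat g=g\}$, we have
  $B[g]=B[\hat g]\in\Gamma$. It therefore suffices to show that
  $e_j(B[\hat g])=0$ almost everywhere on $\{\hat g<g\}$.

  Suppose that $\hat g(x)<g(x)$, that $\hat g$ has a second-order Taylor
  polynomial $T(y)$ in normal coordinates at $x$, and that $B[\hat g](x)$ is
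  interior to $\Gamma$. Put $Q(y):=T(y)+\theta(r^2/2-|y|^2)$. If we choose
  $\theta>0$ small and then $r>0$ small, then $B[Q]\in\Gamma$ and $Q<g$ on the ball
  $|y|\le r$, while $Q<\hat g$ near its boundary. Replacing $\hat g$ by
  $\max\{\hat g,Q\}$ on this ball gives a member of $\cF$ that exceeds $\hat g$ at
  $x$. This is impossible. So $B[\hat g]\in\partial\Gamma$ almost everywhere on
  $\{\hat g<g\}$, and (G1) applies.

  \emph{Step 3: $\int e_j(B[\hat g])\,d\sigma\ge V(h)$.} Let $\psi:=\hat g-h$ and
  \[
    B_t:=A[h]+t\Hess\psi=A[h+t\psi]-t\psi I .
  \]
  Both $B_0=A[h]$ and $B_1=B[\hat g]$ lie in $\Gamma$. Mollifying $h$ and $\psi$
  simultaneously, we may assume that they are smooth. Then $B_t\in\Gamma$
  everywhere for $0\le t\le1$. For each constant $c$, the field
  $\dot e_j(A[h+t\psi]-cI)=\dot e_j(A[h+t\psi-c])$ is divergence-free by (G3).
  The chain rule and \eqref{shift} now give
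  \[
    \dv\dot e_j(B_t)=-jt\,\dot e_{j-1}(B_t)\nabla\psi ,
  \]
  where $\dot e_0=0$. Integrating by parts and using (G2), we conclude that
  \[
    \frac{d}{dt}\int e_j(B_t)\,d\sigma
    =\int\ip{\dot e_j(B_t)}{\Hess\psi}\,d\sigma
    =jt\int\ip{\dot e_{j-1}(B_t)\nabla\psi}{\nabla\psi}\,d\sigma\ge0 .\qedhere
  \]
\end{proof}

The last lemma is a Brunn--Minkowski inequality. For $j=d$, the admissible
functions are support functions of convex bodies, $V$ is the surface area divided
by that of $S^d$, and the inequality is classical \cite[Section 7.4]{Sch}.
Inequalities of this kind for general $j$ were obtained by Guan, Ma, Trudinger
and Zhu~\cite{GMTZ}. Our functions need not be positive, so we include a proof,
which follows the Bochner method of Shenfeld and van Handel~\cite{SvH}.

\begin{lemma}\label{bm}
  The functional $V^{1/j}$ is concave on the cone of admissible functions.
\end{lemma}

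\begin{proof}
  For $j=1$ it is linear, so let $j\ge2$. After mollifying and adding a small
  constant, it suffices to check the second derivative at a smooth $h$ for which
  $A:=A[h]$ is everywhere interior to $\Gamma$. Let $D(X,Y)$ be the second
  derivative of $e_j$ at $A$, divided by $j(j-1)$, and put
  \[
    \mathcal Q(\phi,\psi):=\int D(A[\phi],A[\psi])\,d\sigma .
  \]
  By homogeneity, we have to prove that
  $\mathcal Q(\phi,h)^2\ge\mathcal Q(\phi,\phi)\mathcal Q(h,h)$ for smooth $\phi$.
  As $\mathcal Q(h,h)=V(h)>0$, it is enough to show that $\mathcal Q$ has only
  one positive eigenvalue.

  Differentiating (G3) in the direction $\psi$ shows that the tensor field
  representing $X\mapsto D(X,A[\psi])$ is divergence-free. Hence
  $\mathcal Q(\phi,\psi)=\int\phi\,D(I,A[\psi])\,d\sigma$. By \eqref{shift}, we have
  $D(I,X)=\ip{\dot e_{j-1}(A)}{X}/(j-1)$ and $D(I,I)=e_{j-2}(A)>0$. So
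  $\mathcal Q$ is represented on $L^2(e_{j-2}(A)\,d\sigma)$ by the operator
  \[
    \cA\psi:=\frac{D(I,A[\psi])}{D(I,I)}
    =\psi+\frac{\dv(\dot e_{j-1}(A)\nabla\psi)}{(j-1)\,e_{j-2}(A)} .
  \]
  This operator is self-adjoint, and elliptic by (G2). Its spectrum is discrete,
  and its largest eigenvalue is $1$ and is simple.

  The concavity of $e_j^{1/j}$ implies that at each point the form $D$ has only
  one positive eigenvalue. Therefore $D(I,X)^2\ge D(X,X)D(I,I)$ for all $X$.
  Taking $X=A[\phi]$ and integrating gives $\|\cA\phi\|^2\ge\ip{\phi}{\cA\phi}$.
  Thus every eigenvalue $\theta$ of $\cA$ satisfies $\theta^2\ge\theta$, and all
  eigenvalues other than $1$ are nonpositive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
  Write $P_i=\{x:p_i\le z_i\le q_i\}$ with $z_i=\ip{x}{u_i}$, and let $E_i$ be the
  projection associated with $u_i$.

  (a) Choose continuous functions $\chi_i\ge\one_{[p_i,q_i]}$ so that the numbers
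  $\lambda_i:=\int\chi_i\rho\big/\!\int\rho$ have sum less than $1$. By
  Lemma~\ref{potential} and Remark~\ref{constant}, there are $C^2$ functions $f_i$
  with
  \[
    M_i:=\Hess f_i+\lambda_iI=k\chi_i(z_i)E_i+\tau_i(I-kE_i),\qquad\tau_i\ge0.
  \]
  Let $x$ be a maximum point of $\sum_if_i$. At this point,
  $\sum_iM_i\le(\sum_i\lambda_i)I$. Suppose that $x\in P_1$, say, and set
  \[
    T:=E_1+\frac{k-1}{d-1}(I-E_1),
  \]
  or $T:=I$ if $d=1$. Then $0\le T\le I$ and $\tr T=k$. Since $0\le\tr TE_i\le1$,
  we have $\tr TM_i\ge0$ for all $i$. Since $\tr TE_1=1$, we have
  $\tr TM_1=k\chi_1(z_1)\ge k$. So
  \[
    k\le\sum_i\tr TM_i\le k\sum_i\lambda_i<k,
  \]
  a contradiction. Hence $x$ is uncovered.

  (b) Take $j:=d/k$. For an orthogonal projection $E$ of rank one,
  $e_r(I-sE)=1-sr/d$. Letting $s\uparrow k$, we find that
  \begin{equation}\label{boundary}
    I-kE\in\Gamma\qquad\text{and}\qquad e_j(I-kE)=0 .
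  \end{equation}
  Write $Z=\{x:|x_1|\le a\}$, and take $H$ and $\eta=1-H$ from Lemma~\ref{model}.
  By \eqref{boundary} and Lemma~\ref{model}(i), the functions $h_i(x):=H(z_i)$ are
  admissible, with $V(h_i)=1-\sigma(Z)$. The weights
  $\lambda_i:=w_k(P_i)/w_k(Z)$ sum to $1$, so Lemma~\ref{bm} shows that
  $h:=\sum_i\lambda_ih_i$ satisfies $V(h)\ge1-\sigma(Z)$.

  By Lemma~\ref{model}(ii), we can apply Lemma~\ref{potential} with
  $\chi=\one_{[p_i,q_i]}$ and $\lambda=\lambda_i$. We obtain $f_i\in C^{1,1}$ such
  that, almost everywhere,
  \[
    M_i:=\Hess f_i+\lambda_i(1-h_i)I=k\one_{P_i}E_i+\tau_i(I-kE_i)\in\Gamma .
  \]
  For $g:=-\sum_if_i$, this gives
  \[
    B:=\Hess g+hI=I-\sum_iM_i .
  \]
  Consider a point where these relations hold and $B\in\Gamma$. By (G1),
  $e_j(B)\le e_j(I)=1$. If the point lies in $P_i$, then (G1) and
  \eqref{boundary} give the stronger bound
  \[
    e_j(B)\le e_j(I-M_i)=e_j\bigl((1-\tau_i)(I-kE_i)\bigr)=0 .
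  \]
  Lemma~\ref{abp} now yields
  \begin{equation}\label{final}
    1-\sigma(P_1\cup\dots\cup P_n)\ge\int_{\{B\in\Gamma\}}e_j(B)\,d\sigma
    \ge V(h)\ge1-\sigma(Z),
  \end{equation}
  as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
  The inequality is the case $k=1$ of Theorem~\ref{main3}(b), and the
  configurations described in the theorem attain it.

  Conversely, suppose that $d\ge2$ and that equality holds. By Remark~\ref{lens},
  the $h_i$ are the support functions of congruent lenses $L_i$ with axes $u_i$.
  By \eqref{final}, the body $\sum_i\lambda_iL_i$ has the same surface area as each
  $L_i$. For convex bodies with interior points in $\R^{d+1}$, $d\ge2$, equality in
  the Brunn--Minkowski inequality for surface area forces the bodies to be
  homothetic \cite[Sections 7.4 and 7.6]{Sch}. Hence $u_i=\pm u_1$ for all $i$.

  The union of the segments is now given by a finite union
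  $J\subset[-\pi/2,\pi/2]$ of intervals of latitudes, of total length $\omega$. Its
  measure is proportional to $\int_J\cos^{d-1}s\,ds$. The integrand decreases
  strictly in $|s|$, so equality requires $J=[-\omega/2,\omega/2]$. The intervals
  then have disjoint interiors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
  Discard the planks that meet $S^d$ in at most one point. This affects neither
  the covered measure nor, since planks are closed, the property of covering
  $S^d$. Each remaining plank cuts out a segment whose $2$-width is at most the
  width of the plank. As $w_2(S^d)=2$, both assertions follow from
  Theorem~\ref{main3} with $k=2$.
\end{proof}

\section{Other corollaries}\label{corollaries}

The first three corollaries sharpen statements of \cite{JP} by bounding a measure
where those statements produce a single great sphere or point. A \emph{cap} of
radius $r$ is a closed ball of radius $r$ in the angular metric.

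\begin{corollary}
  Given caps on $S^d$ of total radius $r<\pi/2$, the probability that a uniformly
  random great sphere meets one of them is at most the probability that it meets a
  single cap of radius $r$.
\end{corollary}

\begin{proof}
  The great sphere $x^\perp\cap S^d$ meets the cap with center $u_i$ and radius
  $r_i$ exactly when $x$ lies in the zone with axis $u_i$ and width $2r_i$. Now use
  Theorem~\ref{main1}.
\end{proof}

\begin{corollary}
  Let $D_1,\dots,D_n$ be caps of radii $r_1,\dots,r_n<\pi/2$, and suppose that
  $r:=\sum_ir_i-(n-1)\pi/2>0$. If $D$ is a cap of radius $r$, then
  \[
    \sigma\Bigl(\bigcap_{i=1}^n(D_i\cup-D_i)\Bigr)\ge\sigma(D\cup-D),
  \]
  and this is best possible for all such radii.
\end{corollary}

\begin{proof}
  Up to null sets, the complements of the sets $D_i\cup-D_i$ are zones of total
  width $\pi-2r$, so Theorem~\ref{main1} gives the inequality.

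  For sharpness in the stated form, take $d=1$ and place the $n$ zones side by
  side, so that they do not overlap. Their complement then has measure exactly
  $\sigma(D\cup-D)$.
\end{proof}

For $d\ge2$ and $n\ge2$, the inequality in the last corollary is strict by the
equality case of Theorem~\ref{main1}; the sharpness assertion concerns $d=1$.

\begin{corollary}
  Let $D$ be a cap of radius $r<\pi/2$. Zones of total width $\omega<2r$ leave
  uncovered a part of $D$ whose measure is at least that of a cap of radius
  $r-\omega/2$.
\end{corollary}

\begin{proof}
  As in \cite{JP}, add the zone of width $\pi-2r$ lying between $D$ and $-D$. Apply
  Theorem~\ref{main1}, and note that the uncovered set is symmetric about the
  origin.
\end{proof}

A.~Bezdek~\cite{ABez} conjectured that planks covering the unit disk with a small
concentric hole still have total width at least $2$. This was recently proved by
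Bakaev and Yehudayoff~\cite{BY}. In $\R^3$, Kuperberg observed that the hole may
have any size (see \cite{ABez,BY}). Theorem~\ref{main2} extends his observation to
all higher dimensions.

\begin{corollary}
  Let $m\ge3$ and $0<r<1$. Finitely many planks covering the shell
  $\{x\in\R^m:r\le|x|\le1\}$ have total width at least $2$.
\end{corollary}

\begin{proof}
  The planks cover $S^{m-1}$.
\end{proof}

\section{Concluding remarks}\label{open}

The integrality of $d/k$ was used only in \eqref{boundary}, to find an elementary
symmetric function vanishing at $I-kE$. We expect that it is unnecessary, but we
have not been able to remove it.

\begin{conjecture}\label{allk}
  The conclusion of Theorem~\ref{main3}(b) holds for every real $k\in[1,d]$.
\end{conjecture}

The case $k=2$ would extend the second half of Theorem~\ref{main2} to odd $d$; the
first open dimension is $d=3$. Forgetting two coordinates maps $\sigma$ to the
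uniform measure on the unit ball of $\R^{d-1}$. So the volume bound of Bakaev and
Polyanskii~\cite{BP} is the special case of $k=2$ in which the axes span a
subspace of dimension at most $d-1$. In particular, Theorem~\ref{main2} contains
that bound for balls of odd dimension.

Theorem~\ref{main1} is optimal for spherical segments of any prescribed widths,
and for zones of any prescribed total width. If one insists on $n\ge2$ zones of
equal width, a smaller bound is expected. The following conjecture of
Kunisky~\cite[Conjecture 4.1]{Kun} does not follow from our results.

\begin{conjecture}[Kunisky]
  The union of $n$ zones of a given common width has the largest measure when their
  axes are evenly spaced lines in a plane.
\end{conjecture}

Finally, we do not settle Fejes T\'oth's question \cite{FT,JP} on covering an
arbitrary convex spherical domain by zones, nor the conjecture of \cite{GKP2} on
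neighborhoods of unequal widths of algebraic hypersurfaces.

\begin{thebibliography}{99}

\bibitem{BP} E.~Bakaev and A.~Polyanskii. Optimal partial plank coverings.
arXiv:2607.27483, 2026.

\bibitem{BY} E.~Bakaev and A.~Yehudayoff. Volume stability of plank covers.
arXiv:2609.30409, 2026.

\bibitem{Bang} T.~Bang. A solution of the ``plank problem''.
\emph{Proc. Amer. Math. Soc.} 2 (1951), 990--993.

\bibitem{BT} E.~Bedford and B.~A. Taylor. The Dirichlet problem for a complex
Monge--Amp\`ere equation. \emph{Invent. Math.} 37 (1976), 1--44.

\bibitem{ABez} A.~Bezdek. Covering an annulus by strips.
\emph{Discrete Comput. Geom.} 30 (2003), 177--180.

\bibitem{KBez} K.~Bezdek. Tarski's plank problem revisited. In
\emph{Geometry---Intuitive, Discrete, and Convex}, Springer, 2013, 45--64.

\bibitem{CNS} L.~Caffarelli, L.~Nirenberg and J.~Spruck. The Dirichlet problem for
nonlinear second order elliptic equations, III. \emph{Acta Math.} 155 (1985),
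261--301.

\bibitem{FT} L.~Fejes T\'oth. Exploring a planet. \emph{Amer. Math. Monthly} 80
(1973), 1043--1044.

\bibitem{Gar} L.~G{\aa}rding. An inequality for hyperbolic polynomials.
\emph{J. Math. Mech.} 8 (1959), 957--965.

\bibitem{GKP1} A.~Glazyrin, R.~Karasev and A.~Polyanskii. Covering by planks and
avoiding zeros of polynomials. \emph{Int. Math. Res. Not.} (2023);
arXiv:2112.05382.

\bibitem{GKP2} A.~Glazyrin, R.~Karasev and A.~Polyanskii. Extensions of polynomial
plank covering theorems. \emph{Bull. Lond. Math. Soc.} (2024); arXiv:2211.10886.

\bibitem{GMTZ} P.~Guan, X.-N. Ma, N.~Trudinger and X.~Zhu. A form of
Alexandrov--Fenchel inequality. \emph{Pure Appl. Math. Q.} 6 (2010), 999--1012.

\bibitem{JP} Z.~Jiang and A.~Polyanskii. Proof of L\'aszl\'o Fejes T\'oth's zone
conjecture. \emph{Geom. Funct. Anal.} 27 (2017), 1367--1377.

\bibitem{Kun} D.~Kunisky. A revision of Litvak's conjecture on Gaussian minima and
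a volumetric zone conjecture. arXiv:2605.02023, 2026.

\bibitem{Moese} H.~Moese. Przyczynek do problemu A.~Tarskiego: ``O stopniu
r\'ownowa\.zno\'sci wielok\k{a}t\'ow''. \emph{Parametr} 2 (1932), 305--309.

\bibitem{OM} O.~Ortega-Moreno. An optimal plank theorem.
\emph{Proc. Amer. Math. Soc.} 149 (2021), 1225--1237.

\bibitem{Pol} A.~Polyanskii. A cap covering theorem. \emph{Combinatorica} 41
(2021), 695--702.

\bibitem{Rei} R.~C. Reilly. Variational properties of functions of the mean
curvatures for hypersurfaces in space forms. \emph{J. Differential Geom.} 8
(1973), 465--477.

\bibitem{Sch} R.~Schneider. \emph{Convex Bodies: The Brunn--Minkowski Theory},
second edition. Cambridge University Press, 2014.

\bibitem{SvH} Y.~Shenfeld and R.~van Handel. Mixed volumes and the Bochner method.
\emph{Proc. Amer. Math. Soc.} 147 (2019), 5385--5402.

\bibitem{Zhao} Y.~Zhao. Exploring a planet, revisited. \emph{Amer. Math. Monthly}
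129 (2022), 678--680.

\end{thebibliography}

\end{document}
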